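\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Ll}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\bpr}{\textit{Proof}: }
\newcommand{\epr}{~$\blacksquare$\medskip}

\title{The linear $\SL_2(\Z)$-action on $\T^n$: orbit equivalence rigidity and classification of the factors}
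\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\renewcommand{\thefootnote}{}\footnotetext{Primary 37A20; Secondary 46L36, 28D15, 22E40. Keywords: orbit equivalence, toral automorphism, sub-equivalence relation, outer automorphism group, type II$_1$ factor.}}

\begin{abstract}
For $n\geq 2$, let $\Ss_n$ be the orbit equivalence relation of the action of $\SL_2(\Z)$ on $\T^n$ given by binary forms of degree $n-1$, and let $N_n$ be its II$_1$ factor. We show that an ergodic sub-equivalence relation of $\Ss_n$ either is amenable or determines $n$ and, off sets of small measure, the Lipschitz structure of the torus. Between strongly irreducible and proximal groups of toral automorphisms, which include all non-amenable subgroups of $\SL_2(\Z)$ acting on any $\T^n$, every stable orbit equivalence comes from an affine conjugacy. It follows that no two of the factors $N_n$ are stably isomorphic, which answers a question of Jolissaint and Valette. It also follows that $\Out(\Ss_n)$ is an explicit finite group, of order $2$ when $n=2$.
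\end{abstract}

\section{INTRODUCTION}

Let $n\geq 2$, and let $P_{n-1}(\R)$ be the space of real binary forms of degree $n-1$. The group $\GL_2(\R)$ acts on it by substitution:
\[
(\rho_{n-1}(g)P)(s,t)=P((s,t)g).
\]
In the basis of monomials, $G_n=\rho_{n-1}(\SL_2(\Z))$ is a subgroup of $\SL_n(\Z)$. It therefore acts on $\T^n=\R^n/\Z^n$, preserving the Haar probability measure $\lambda_n$. We write $\Ss_n$ for the orbit equivalence relation of this \emph{linear action}, and we put $N_n=L^\infty(\T^n)\rtimes G_n$.

Jolissaint and Valette proved that every ergodic sub-equivalence relation of $\Ss_n$ is amenable or rigid in Popa's sense (Theorem 1.3 of \cite{JV}). The case $n=2$ is due to Ioana \cite{Io1}. Using $\ell^2$-Betti numbers, they also showed that $N_n$ remembers the parity of $n$, and they asked whether it remembers $n$ (Theorem 1.4 and Remark 4.6 of \cite{JV}). Recently Jolissaint \cite{Jol} proved that $N_n$ is solid, extending a theorem of Ozawa \cite{Oz}. None of these properties separates two integers of the same parity.

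Our first result adds a new conclusion to the non-amenable side of the dichotomy. Let $\Rr$ and $\Rr'$ be ergodic measure-preserving equivalence relations on $\T^n$ and $\T^m$. A \emph{stable isomorphism} from $\Rr$ to $\Rr'$ is a Borel bijection $\theta:X\to Y$ between sets of positive measure, which preserves the normalized measures and carries $\Rr|_X$ onto $\Rr'|_Y$, up to null sets.

\begin{Thm}\label{Dicho}
Let $n,m\geq2$, and let $\Rr\subset\Ss_n$ and $\Rr'\subset\Ss_m$ be ergodic sub-equivalence relations. Either $\Rr$ is amenable, or the following hold whenever $\theta:X\to Y$ is a stable isomorphism from $\Rr$ to $\Rr'$:
\begin{enumerate}
\item[(i)] $n=m$;
\item[(ii)] for every $\eps>0$, the map $\theta$ is bi-Lipschitz on a subset of $X$ whose complement in $X$ has measure at most $\eps$.
\end{enumerate}
\end{Thm}

The first alternative cannot be removed: every $\Ss_n$ contains ergodic amenable subrelations, and all of these are isomorphic \cite{CFW}.

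For relations defined by subgroups we determine all stable isomorphisms, in a wider setting. A subgroup $\Gamma$ of $\GL_n(\Z)$ is \emph{strongly irreducible} if all its finite index subgroups are irreducible on $\R^n$. It is \emph{proximal} if it contains a proximal matrix, that is, one with a simple eigenvalue strictly larger in modulus than the others. Every non-amenable subgroup of $G_n$ has both properties, and so has every Zariski dense subgroup of $\SL_n(\Z)$. Let $\Rr_\Gamma$ be the orbit equivalence relation of $\Gamma$ on $\T^n$, and let $\Fix(\Gamma)\subset\T^n$ be the group of its fixed points.

\begin{Thm}\label{OE}
Let $n,m\geq 2$, and let $\Gamma\subset\GL_n(\Z)$ and $\Lambda\subset\GL_m(\Z)$ be strongly irreducible and proximal subgroups. Let $\theta:X\to Y$ be a stable isomorphism from $\Rr_\Gamma$ to $\Rr_\Lambda$. Then $n=m$, $\lambda_n(X)=\lambda_n(Y)$, and there are $A\in\GL_n(\Z)$ and $z\in\Fix(\Lambda)$ such that
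\[
A\Gamma A^{-1}=\Lambda\qquad\text{and}\qquad \theta(x)\in\Lambda\cdot(Ax+z)\quad\text{for almost every }x\in X.
\]
\end{Thm}

For finite index subgroups of $\SL_n(\Z)$ with $n\geq3$, results of this kind are due to Furman \cite{Fur} and rest on Zimmer's cocycle superrigidity. That tool is not available for free groups. The closest precedent for free groups is Ioana's rigidity theorem for compact actions with spectral gap \cite{Io2}, which concerns isometric actions.

Popa \cite{Po} showed that the outer automorphism group of $\Ss_2$ is countable. Theorem \ref{OE} computes it.

\begin{Cor}\label{CorOut}
Let $\Gamma\subset\GL_n(\Z)$ be strongly irreducible and proximal, with normalizer $\mathcal N(\Gamma)$ in $\GL_n(\Z)$. Then $\Fix(\Gamma)$ is finite and
\[
\Out(\Rr_\Gamma)\cong\Fix(\Gamma)\rtimes(\mathcal N(\Gamma)/\Gamma).
\]
In particular,
\[
\Out(\Ss_n)\cong
\begin{cases}
\Fix(G_n)\rtimes C_2&\text{for even }n,\\
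\Fix(G_n)\rtimes(C_2\times C_2)&\text{for odd }n,
\end{cases}
\]
and $\Out(\Ss_2)\cong C_2$.
\end{Cor}

Popa's uniqueness theorem for HT Cartan subalgebras transfers these results to the factors. Below, $Q^t$ is the amplification of $Q$ by $t$.

\begin{Thm}\label{Factors}
Let $n,m\geq2$ and $t>0$.
\begin{enumerate}
\item[(1)] Let $L^\infty(\T^n)\subset Q\subset N_n$ and $L^\infty(\T^m)\subset Q'\subset N_m$ be non-amenable subfactors. If $Q^t\cong Q'$, then $n=m$. In particular, $N_n$ and $N_m$ are not stably isomorphic for $n\neq m$.
\item[(2)] Let $\Gamma\subset G_n$ and $\Lambda\subset G_m$ be non-amenable subgroups. Then $(L^\infty(\T^n)\rtimes\Gamma)^t\cong L^\infty(\T^m)\rtimes\Lambda$ if and only if $t=1$, $n=m$, and $\Gamma$ is conjugate to $\Lambda$ in $\GL_n(\Z)$.
\item[(3)] $\Out(N_n)\cong H^1(\Ss_n,\T)\rtimes\Out(\Ss_n)$.
\end{enumerate}
\end{Thm}

For example, for $k\geq2$ the matrices $\left(\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\k&1\end{smallmatrix}\right)$ generate a free group $\Gamma_k$ of rank two, and $k$ is the largest integer modulo which $\Gamma_k$ is trivial. So the factors $L^\infty(\T^2)\rtimes\Gamma_k$ are pairwise non-isomorphic, although their $\ell^2$-Betti numbers agree.

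Section 2 introduces a class of equivalence relations that covers both Theorem \ref{Dicho} and Theorem \ref{OE}. Section 3 proves Theorem \ref{Dicho}. Its main ingredient is Proposition \ref{Steer}, which pulls two nearby points apart while keeping them in a set where $\theta$ is continuous. Comparing the cocycles at nearby points is an idea taken from \cite{Io1,Io2}. That an expanding Zariski dense action can force regularity was shown for topological conjugacies by Gorodnik, Hitchman and Spatzier \cite{GHS}. Section 4 derives Theorem \ref{OE} and Corollary \ref{CorOut} with the help of a theorem of Benoist and Quint. Section 5 proves Theorem \ref{Factors}.

\section{IRREDUCIBILITY AND PROXIMALITY}

Vectors carry the Euclidean norm and matrices the operator norm. We write $|x-x'|$ for the quotient distance on a torus, and $\Gr_k$ for the Grassmannian of $k$-dimensional subspaces of $\R^n$. A matrix $g\in\GL_n(\Z)$ has determinant $\pm1$, so $\|g\|\geq1$ and $\|{\wedge^2}g\|\geq1$.

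A \emph{toral relation} is an ergodic Borel equivalence relation $\Rr$ on a set $X\subset\T^n$ of positive measure, with $n\geq2$, whose classes are contained in $\GL_n(\Z)$-orbits. It preserves the normalized Haar measure $\mu$ of $X$. After discarding a null set, the points of $X$ have trivial stabilizers in $\GL_n(\Z)$. The formula
\[
y=a(y,x)\,x\qquad((y,x)\in\Rr)
\]
then defines a cocycle $a:\Rr\to\GL_n(\Z)$.

Let $[\Rr]$ be the full group, and let $[[\Rr]]$ be the set of Borel injections $\phi:\dom\phi\to X$ with $\phi x\sim x$ on $\dom\phi\subset X$. We put $a_\phi(x)=a(\phi x,x)$. By \cite{FM}, there is a countable subgroup $\Delta$ of $[\Rr]$ whose orbits are the classes of $\Rr$.

\begin{Def}\label{Nondeg}
A toral relation is \emph{non-degenerate} if it satisfies the following two conditions.
\begin{enumerate}
\item[(I)] For $0<k<n$, there is no measurable field $(\nu_x)_{x\in X}$ of probability measures on $\Gr_k$ with $\nu_y=a(y,x)_*\nu_x$ for almost all $(y,x)\in\Rr$.
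\item[(P)] For every $\eta>0$, every non-null subset of $X$ contains equivalent points $x,y$ with $\|{\wedge^2}a(y,x)\|\leq\eta\|a(y,x)\|^2$.
\end{enumerate}
\end{Def}

Condition (I) also excludes non-zero equivariant fields of finite positive measures, because the total mass of such a field is constant by ergodicity.

\begin{Lem}\label{Match}
For every Borel set $\Bb\subset\Rr$ there is $\phi\in[[\Rr]]$ with the following properties: $(\phi x,x)\in\Bb$ for all $x\in\dom\phi$, and no pair in $\Bb$ has both entries outside $\dom\phi\cup\ran\phi$.

Consequently, if (P) holds, then for every $\eta>0$ there is $\phi\in[[\Rr]]$ with $\mu(\dom\phi)\geq1/2$ and $\|{\wedge^2}a_\phi\|\leq\eta\|a_\phi\|^2$ on $\dom\phi$.
\end{Lem}

\bpr Enumerate $\Delta=\{f_1,f_2,\dots\}$. At stage $i$, put $\phi x=f_ix$ whenever $(f_ix,x)\in\Bb$, the point $x$ is not yet in the domain, and $f_ix$ is not yet in the range. This proves the first assertion. Applied to the pairs described in (P), it gives $\phi$ for which $\dom\phi\cup\ran\phi$ is conull.\epr

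\begin{Prop}\label{Examples}
Let $X\subset\T^n$ have positive measure.
\begin{enumerate}
\item[(1)] Every non-amenable ergodic subrelation of $\Ss_n|_X$ is non-degenerate.
\item[(2)] If $\Gamma\subset\GL_n(\Z)$ is strongly irreducible and proximal, then its finite index subgroups are ergodic on $\T^n$, and $\Rr_\Gamma|_X$ is non-degenerate.
\end{enumerate}
\end{Prop}

\bpr (1) Call the subrelation $\Rr$. By the Cartan decomposition of $\SL_2(\R)$, the ratio $\|{\wedge^2}\rho_{n-1}(g)\|/\|\rho_{n-1}(g)\|^2$ is comparable to $\|g\|^{-2}$. It is therefore at most $\eta$ outside a finite subset of $\SL_2(\Z)$. Almost every class of $\Rr$ meets a given non-null set infinitely often, so (P) holds.

Suppose that $(\nu_x)$ is an equivariant field on $\Gr_k$. If $P_1,\dots,P_k$ is a basis of a subspace of $P_{n-1}(\R)$, the Wronskian $\det(\partial_s^{k-j}\partial_t^{j-1}P_i)$ is a non-zero form of degree $k(n-k)\geq 1$. This classical covariant defines a continuous $\SL_2(\R)$-equivariant map from $\Gr_k$ to the projective space of $P_{k(n-k)}(\R)$. The action of $\SL_2(\Z)$ on that projective space is topologically amenable, by Proposition 3.5 of \cite{JV}. Hence there are continuous maps $\zeta_i:\Gr_k\to\operatorname{Prob}(G_n)$ such that
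\[
\sup_W\|\gamma\zeta_i(W)-\zeta_i(\gamma W)\|_1\to0\qquad(\gamma\in G_n).
\]
Push the measure $\int\zeta_i\,d\nu_x$ forward by $g\mapsto g^{-1}x$. We obtain probability measures $\xi_i^x$ on the orbit $G_nx$ with $\|\xi_i^x-\xi_i^y\|_1\to0$ for almost all $(y,x)\in\Rr$.

Enumerate $G_n=\{g_1,g_2,\dots\}$. Map $u\in G_nx$ to $g_ju$, where $j$ is the least index with $g_ju\in[x]_\Rr$. This map depends only on the class $[x]_\Rr$. The images of the $\xi_i^x$ are thus asymptotically invariant probability measures on the classes of $\Rr$. So $\Rr$ is amenable, a contradiction.

(2) A finite index subgroup that is not ergodic has a finite orbit on the non-trivial characters of $\T^n$. A further finite index subgroup then preserves a hyperplane, which is excluded.

Let $h\in\Gamma$ be proximal, with dominant eigenvector $v^+$ and complementary invariant hyperplane $V^-$. Since $\|{\wedge^2}h^j\|/\|h^j\|^2\to0$, Poincar\'e recurrence gives (P).

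An equivariant field on $X$ extends to $\T^n$, and its integral is a $\Gamma$-invariant probability measure on $\Gr_k$. Almost every $W$ is recurrent under $h$. If $W\not\subset V^-$, then all limit points of $h^jW$ contain $v^+$. Hence there is $W\in\Gr_k$ such that every $\gamma\in\Gamma$ satisfies $\gamma W\subset V^-$ or $v^+\in\gamma W$. Both conditions on $\gamma$ are Zariski closed. So one of them holds on the whole Zariski identity component of $\Gamma$, which has finite index. In either case that subgroup is reducible, a contradiction.\epr

\section{A REFINEMENT OF IOANA'S DICHOTOMY}

Throughout this section, $\Rr$ and $\Rr'$ are non-degenerate toral relations on $X\subset\T^n$ and $Y\subset\T^m$, and $\theta:X\to Y$ is an isomorphism between them that preserves the normalized measures. We discard null sets once and for all. A second cocycle $b:\Rr\to\GL_m(\Z)$ is defined by
\[
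\theta y=b(y,x)\,\theta x ,
\]
and we put $b_\phi(x)=b(\phi x,x)$.

\subsection{TWO CONSEQUENCES OF IRREDUCIBILITY}

The first lemma is a uniform version of strong ergodicity. Its proof uses microlocal defect measures \cite{Ger}, and is related to the use of the projective boundary of $\Z^n$ in \cite{Oz,Jol}.

\begin{Lem}\label{Mix}
For every $\eta>0$ there is a finitely supported probability measure $p$ on $[\Rr]$ such that the operator $Pf=\sum_gp(g)\,f\circ g$ satisfies
\[
\|P1_E-\mu(E)\|_2\leq\eta\qquad\text{for all Borel sets }E\subset X.
\]
\end{Lem}

\bpr Let $p_0$ be a symmetric probability measure with support $\Delta$ and $p_0(e)\geq1/2$. Its operator $P_0$ on $L^2(X,\mu)$ satisfies $0\leq P_0\leq1$. It suffices to show that $\sup_E\|P_0^j1_E-\mu(E)\|_2\to0$, since we can then truncate a convolution power of $p_0$.

Suppose not. Then there are functions $f_j=P_0^j1_{E_j}-\mu(E_j)$ with $\inf_j\|f_j\|_2>0$. They have mean zero and satisfy $|f_j|\leq1$. Moreover
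\[
\sum_gp_0(g)\|f_j\circ g-f_j\|_2^2=2\langle(1-P_0)f_j,f_j\rangle\leq2\max_{0\leq t\leq1}t^{2j}(1-t)\to0 .
\]
Since the $f_j$ are uniformly bounded, it follows that $f_j\circ\phi-f_j\to0$ in $L^2(\dom\phi)$ for all $\phi\in[[\Rr]]$. By ergodicity, $f_j\to0$ weakly.

Extend $f_j$ by zero to $\T^n$ and fix a free ultrafilter $\mathcal U$. For a Borel set $E\subset X$, define a measure on $\Gr_{n-1}$ as the weak$^*$ limit
\[
\nu_E=\lim_{j\to\mathcal U}\ \sum_{l\in\Z^n\setminus\{0\}}\big|\widehat{1_Ef_j}(l)\big|^2\,\delta_{l^\perp}.
\]
Its mass is $\lim_{\mathcal U}\int_Ef_j^2\,d\lambda_n\leq\lambda_n(E)$, and $\nu_X\neq0$.

We claim that $E\mapsto\nu_E$ is additive. For $\psi\in C(\Gr_{n-1})$, let $\Pi$ be the Fourier multiplier with symbol $\psi(l^\perp)$, set equal to $0$ at $l=0$. We must show that
\[
\langle\Pi(1_Ef_j),1_{E'}f_j\rangle\to0\qquad\text{when }E\cap E'=\emptyset .
\]
Since $|f_j|\leq1$, inner regularity reduces this to compact $E$ and $E'$. Choose a real $\chi\in C(\T^n)$ equal to $1$ on $E$ and to $0$ on $E'$. The scalar product is then $\langle[\Pi,\chi](1_Ef_j),1_{E'}f_j\rangle$. The commutator of $\Pi$ with a character is a weighted shift whose weights tend to zero. By uniform approximation, $[\Pi,\chi]$ is compact. The claim follows because $1_Ef_j\to0$ weakly.

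By the claim and the bound on the mass, $\nu_E=\int_E\nu_x\,d\lambda_n(x)$ for a non-zero measurable field $(\nu_x)$ of finite measures. Suppose that $\gamma\in\GL_n(\Z)$ and that $\gamma x\sim x$ for all $x\in E$. Then $(1_Ef_j)\circ\gamma^{-1}-1_{\gamma E}f_j\to0$ in $L^2$. Composition with $\gamma^{-1}$ moves the frequency $l$ to ${}^t\gamma^{-1}l$, whose orthogonal is $\gamma(l^\perp)$. Hence $\nu_{\gamma E}=\gamma_*\nu_E$. So the field is equivariant, contradicting (I).\epr

\begin{Lem}\label{Span}
For every $\eps>0$ there are a finite set $F\subset[\Rr]$ and $c>0$ with the following property. Let $T:X\to M_n(\R)$ be a Borel map with $\|T(x)\|\in\{0,1\}$ for all $x$ and $\mu\{T\neq0\}\geq\eps$. Then the set of $x\in X$ such that
\begin{equation}\label{eqSpan}
\max_{f\in F}\|T(fx)\,a_f(x)\,v\|\geq c\|v\|\qquad\text{for all }v\in\R^n
\end{equation}
has measure at least $\eps/2$.
\end{Lem}

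\bpr Let $F_1\subset F_2\subset\cdots$ be finite sets exhausting $\Delta$. Suppose that, for each $j$, some map $T_j$ violates the conclusion for $F=F_j$ and $c=1/j$.

Let $\Omega$ be the compact space of families $\omega=(\omega_f)_{f\in\Delta}$ of matrices of norm $0$ or $1$. The group $\Delta$ acts on $X\times\Omega$ by $g(x,\omega)=(gx,(\omega_{fg})_f)$. The image $\sigma_j$ of $\mu$ under $x\mapsto(x,(T_j(fx))_f)$ is invariant. Passing to a subsequence, we may assume that $\sigma_j\to\sigma$ weak$^*$ in the dual of $L^1(X;C(\Omega))$. Then $\sigma$ is an invariant probability measure with first marginal $\mu$, and $\sigma\{\omega_e\neq0\}\geq\eps$.

Consider the subspace
\[
W(x,\omega)=\bigcap_{f\in\Delta}\ker\big(\omega_f\,a_f(x)\big).
\]
The cocycle identity gives $W(g(x,\omega))=a_g(x)W(x,\omega)$. Disintegrate $\sigma$ over $X$, restrict the conditional measures to $\{\dim W=k\}$, and push them forward by $W$. This gives an equivariant field of finite measures on $\Gr_k$, which vanishes for $0<k<n$ by (I). Since $W\neq\R^n$ where $\omega_e\neq0$, we get $\sigma\{W=0\}\geq\eps$.

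The set $\{W=0\}$ is the increasing union of the sets
\[
U_i=\Big\{(x,\omega):\ \min_{\|v\|=1}\max_{f\in F_i}\|\omega_f\,a_f(x)\,v\|>1/i\Big\}.
\]
Choose $i$ with $\sigma(U_i)>\eps/2$. The function defining $U_i$ is continuous in $\omega$, so $\liminf_j\sigma_j(U_i)\geq\sigma(U_i)$. But for $j\geq i$ we have $\sigma_j(U_i)\leq\sigma_j(U_j)<\eps/2$, a contradiction.\epr

\subsection{MOVING PAIRS OF NEARBY POINTS}

It is essential in the next proposition that $C$ and $\beta$ do not depend on $\phi$. The set $K$ is built by a pruning procedure of the kind used for expander graphs.

\begin{Prop}\label{Steer}
For every $\eps\in(0,1)$ there are $C\geq1$ and $\beta>0$ with the following property. Let $\phi\in[[\Rr]]$ satisfy $\mu(\dom\phi)\geq\eps$, and let $X_0\subset X$ satisfy $\mu(X_0)\geq1-\beta$. Then there are a Borel set $K\subset X_0$ with $\mu(K)\geq1-\eps$, and constants $M\geq 2$ and $\delta>0$, such that:
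\begin{enumerate}
\item[(1)] $\theta|_K$ and its inverse are uniformly continuous.
\item[(2)] Let $x,x'\in K$ with $|x-x'|\leq\delta$, and let $v\in\R^n\setminus\{0\}$. Then there are $y,y'\in K$ with $y\sim x$ and $y'\sim x'$, a point $z\in\dom\phi$, and matrices $\alpha,\alpha'$ of norm at most $C$, such that
\[
a(y,x)=a(y',x')=a_\phi(z)\,\alpha,\qquad b(y,x)=b(y',x')=b_\phi(z)\,\alpha'.
\]
Moreover $a(y,x)$ and $b(y,x)$ have norm at most $M$, and
\[
\|a(y,x)v\|\geq C^{-1}\|a_\phi(z)\|\,\|v\| .
\]
\end{enumerate}
\end{Prop}

\bpr {\bf Step 1: the constants.} Take $F$ and $c\leq1$ from Lemma \ref{Span}, and put $\beta=\eps/(100|F|)$. By Lemma \ref{Mix} and Chebyshev's inequality, there is $p$, with finite support $S$, such that
\begin{equation}\label{eqCheb}
\mu\{|P1_E-\mu(E)|>\eps/20\}\leq\beta\qquad\text{for all }E\subset X.
\end{equation}
Choose $C_0\geq1$ and a set $X_1$ with $\mu(X_1)\geq1-\beta$ on which $a_{fg}$, $b_{fg}$ and $(a_g)^{-1}$ have norm at most $C_0$, for all $f\in F$ and $g\in S$. Put $C=C_0/c$. All these choices depend only on $\eps$.

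\medskip
{\bf Step 2: a set of continuity.} Now let $\phi$ and $X_0$ be given. Put $T=a_\phi/\|a_\phi\|$ on $\dom\phi$ and $T=0$ elsewhere. Let $Z$ be the set where \eqref{eqSpan} holds, so that $\mu(Z)\geq\eps/2$.

For $f\in F$ and $g\in S$, consider the function on $X$ equal to $(a_{\phi fg}(x),b_{\phi fg}(x))$ if $fgx\in\dom\phi$, and to an extra symbol otherwise. It takes values in a countable discrete set. By Lusin's theorem, these finitely many functions and $\theta$ are continuous on a compact set $K_0\subset X$ with $\mu(K_0)\geq1-\beta$. So (1) holds on every subset of $K_0$. The discrete functions take finitely many values on $K_0$, which gives the bound $M$. There is also $\delta>0$ such that each of them takes equal values at any two points of $K_0$ at distance at most $\delta$.

\medskip
{\bf Step 3: pruning.} Put
\[
B_0=\big(X\setminus(X_0\cap X_1\cap K_0)\big)\cup\{P1_Z<\eps/4\}.
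\]
By \eqref{eqCheb}, $\mu(B_0)\leq4\beta$. For $B\subset X$, put $B^*=\bigcup_{f\in F}(\phi f)^{-1}(B)$, so that $\mu(B^*)\leq|F|\mu(B)$. Define an increasing sequence of sets by
\[
B_{j+1}=B_0\cup\{P1_{B_j^*}>\eps/10\}.
\]
If $\mu(B_j)\leq5\beta$, then $\mu(B_j^*)\leq\eps/20$, and \eqref{eqCheb} gives $\mu(B_{j+1})\leq5\beta$. Hence $B=\bigcup_jB_j$ has measure at most $5\beta\leq\eps$. Put $K=X\setminus B$. At every point of $K$,
\[
P1_Z\geq\eps/4\qquad\text{and}\qquad P1_{B^*}=\lim_jP1_{B_j^*}\leq\eps/10 .
\]

\medskip
{\bf Step 4: the move.} Let $x,x',v$ be as in (2). Since $\eps/4>2\eps/10$, there is $g\in S$ with $gx\in Z$, $gx\notin B^*$ and $gx'\notin B^*$. Apply \eqref{eqSpan} at the point $gx$ to the vector $a_g(x)v$. We get $f\in F$ such that $z=fgx$ lies in $\dom\phi$ and
\[
\|a_\phi(z)\,a_{fg}(x)\,v\|\geq c\,\|a_\phi(z)\|\,\|a_g(x)v\|\geq C^{-1}\|a_\phi(z)\|\,\|v\|.
\]
Put $y=\phi fgx$, $y'=\phi fgx'$, $\alpha=a_{fg}(x)$ and $\alpha'=b_{fg}(x)$. By the choice of $\delta$, the point $y'$ is defined, and both cocycles take the same value at $(y,x)$ and at $(y',x')$. Finally $y,y'\in K$, because $gx,gx'\notin B^*$.\epr

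We now iterate the proposition. Using (1), decrease $\delta$ so that $M\delta<1/2$, and so that $M|\theta x-\theta x'|<1/2$ whenever $x,x'\in K$ and $|x-x'|\leq\delta$. Again by (1), there is $\delta'>0$ such that $|\theta x-\theta x'|\geq\delta'$ whenever $x,x'\in K$ and $|x-x'|>\delta$.

Start from $x_0,x_0'\in K$ with $0<|x_0-x_0'|\leq\delta$. As long as the current pair is at distance at most $\delta$, apply (2) to it, taking for $v$ the shortest lift of the difference of the two points. We call the result a \emph{chain}. It consists of pairs $x_j,x_j'\in K$, points $z_j\in\dom\phi$, and matrices $a_j=a(x_j,x_{j-1})$ and $b_j=b(x_j,x_{j-1})$.

Let $v_j\in\R^n$ and $w_j\in\R^m$ be the shortest lifts of $x_j'-x_j$ and $\theta x_j'-\theta x_j$. The vectors $a_jv_{j-1}$ and $b_jw_{j-1}$ are lifts of these differences and have norm less than $1/2$. Therefore $v_j=a_jv_{j-1}$ and $w_j=b_jw_{j-1}$. With $t_j=\|v_j\|/\|v_{j-1}\|$, we have
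\begin{equation}\label{eqStep}
t_j\geq C^{-1}\|a_\phi(z_j)\|,\qquad\|w_j\|\leq C\|b_\phi(z_j)\|\,\|w_{j-1}\|.
\end{equation}
If $t_j\geq2$ at every step, the chain stops at some index $k$, and then
\begin{equation}\label{eqStop}
\delta<\|v_k\|<1/2,\qquad\|w_k\|\geq\delta',\qquad M^k\|v_0\|>\delta .
\end{equation}

\subsection{COMPARISON OF NORMS AND DISTANCES}

\begin{Prop}\label{Norms}
For every $\eps\in(0,1)$ there are $R>0$ and $X_0\subset X$ with $\mu(X_0)\geq1-2\eps$ such that
\[
\|a(y,x)\|^n\leq R\,\|b(y,x)\|^m\qquad\text{for all equivalent }x,y\in X_0 .
\]
\end{Prop}

\bpr Take $C$ from Proposition \ref{Steer} and put $R=2^nC^{n+m}$. Apply Lemma \ref{Match} to the set of pairs with $\|a\|^n>R\|b\|^m$, and let $\phi$ be the resulting map. If $\mu(\dom\phi)<\eps$, the complement of $\dom\phi\cup\ran\phi$ has the required property.

Suppose then that $\mu(\dom\phi)\geq\eps$. Apply Proposition \ref{Steer} to $\phi$, with $X$ in the role of $X_0$, and consider any chain in $K$. Since $\|b_\phi\|\geq1$, we have $\|a_\phi\|\geq2C$. So $t_j\geq2$ by \eqref{eqStep}, and the chain stops at an index $k$. By \eqref{eqStep} again,
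\[
\frac{\|v_j\|^n}{\|w_j\|^m}\geq\frac{R}{C^{n+m}}\,\frac{\|v_{j-1}\|^n}{\|w_{j-1}\|^m}\geq2\,\frac{\|v_{j-1}\|^n}{\|w_{j-1}\|^m}.
\]
With \eqref{eqStop}, this gives $\|v_0\|^n/\|w_0\|^m\leq2^{-k}(\delta')^{-m}$, where $k\to\infty$ as $v_0\to0$. The inverse of $\theta|_K$ is uniformly continuous, so
\[
|x-x'|^n=o\big(|\theta x-\theta x'|^m\big)\qquad\text{as }|\theta x-\theta x'|\to0\text{ with }x,x'\in K.
\]

Let $\theta x$, with $x\in K$, be a Lebesgue density point of $\theta(K)$. For small $r$, the points of $\theta(K)$ within distance $r$ of $\theta x$ form a set of measure comparable to $r^m$. Its preimage lies in a ball of measure $o(r^m)$. This is impossible, since $\theta$ multiplies Haar measure by a constant.\epr

The product estimate in the next proof is a simple form of the avalanche principle of Goldstein and Schlag \cite{GS}.

\begin{Prop}\label{Holder}
For every $\eps\in(0,1/2)$ there are $K\subset X$ with $\mu(K)\geq1-\eps$ and $C'>0$ such that
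\[
|x-x'|^n\leq C'\,|\theta x-\theta x'|^m\qquad(x,x'\in K).
\]
\end{Prop}

\bpr Take $C$ and $\beta$ from Proposition \ref{Steer}. Proposition \ref{Norms}, applied to $\theta^{-1}$, gives $R$ and a set $X_0$ with $\mu(X_0)\geq1-\beta$ on which $\|b\|^m\leq R\|a\|^n$. Lemma \ref{Match} gives $\phi$ with $\mu(\dom\phi)\geq1/2$ and $\|{\wedge^2}a_\phi\|\leq\|a_\phi\|^2/(4C^4)$. Apply Proposition \ref{Steer} to $\phi$ and $X_0$. For pairs of $K$ at distance greater than $\delta$ the inequality is clear, since their images are at distance at least $\delta'$.

Consider the chain starting from a pair at distance at most $\delta$. Each $a_j$ is the product of $a_\phi(z_j)$ and a matrix of norm at most $C$. So \eqref{eqStep} gives
\[
\|a_j\|\leq C^2t_j,\qquad\|{\wedge^2}a_j\|\leq t_j^2/4 .
\]
Since $\|{\wedge^2}a_j\|\geq1$, we have $t_j\geq2$, and the chain stops at an index $k$.

Let $u_0$ be a unit vector, and write $u_j=a_j\cdots a_1u_0=s_jv_j+r_j$ with $s_j\in\R$ and $r_j\perp v_j$. Then
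\[
\|r_j\|\,\|v_j\|=\|u_j\wedge v_j\|\leq4^{-j}(t_1\cdots t_j)^2\|v_0\|,
\]
that is, $\|r_j\|\leq4^{-j}\|v_j\|/\|v_0\|$. From $u_j=s_{j-1}v_j+a_jr_{j-1}$ we get
\[
|s_j-s_{j-1}|\leq\frac{\|a_j\|\,\|r_{j-1}\|}{\|v_j\|}\leq\frac{4^{1-j}C^2}{\|v_0\|}.
\]
As $|s_0|\leq1/\|v_0\|$, it follows that $\|u_k\|\leq4C^2\|v_k\|/\|v_0\|$. By \eqref{eqStop},
\[
\|a(x_k,x_0)\|\leq\frac{2C^2}{\|v_0\|},\qquad\|b(x_k,x_0)\|\geq\frac{\|w_k\|}{\|w_0\|}\geq\frac{\delta'}{\|w_0\|}.
\]
Both $x_0$ and $x_k$ lie in $X_0$. Hence $(\delta'/\|w_0\|)^m\leq R\,(2C^2/\|v_0\|)^n$, which is the desired inequality.\epr

\subsection{PROOF OF THEOREM \ref{Dicho}}

By Proposition \ref{Examples}(1), and since amenability is invariant under stable isomorphism, Theorem \ref{Dicho} is a special case of the following result.

\begin{Thm}\label{Lip}
Let $\theta:X\to Y$ be an isomorphism between non-degenerate toral relations, with $X\subset\T^n$ and $Y\subset\T^m$. Then $n=m$, and $\theta$ is bi-Lipschitz on subsets of $X$ of measure arbitrarily close to $\mu(X)=1$.

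Moreover, there are a Borel map $D:X\to\GL_n(\R)$ and countably many Borel sets $K$, covering $X$ up to a null set, such that
\begin{equation}\label{eqDiff}
\theta(x+v)=\theta(x)+D(x)v+o(\|v\|)\qquad(x\in K,\ x+v\in K,\ v\to0).
\end{equation}
For almost all $(y,x)\in\Rr$,
\begin{equation}\label{eqChain}
b(y,x)=D(y)\,a(y,x)\,D(x)^{-1}.
\end{equation}
\end{Thm}

\bpr Apply Proposition \ref{Holder} to $\theta$ and to $\theta^{-1}$. We get sets $K$ of measure arbitrarily close to $1$ on which
\[
C_1^{-1}|x-x'|^{s}\leq|\theta x-\theta x'|\leq C_1|x-x'|^{s},\qquad s=n/m,
\]
with $C_1$ depending on $K$.

Suppose that $s>1$. Fix a density point $x$ of $K$, a unit vector $u$ and an integer $N\geq1$. For $r$ small enough, there are points $x_0,\dots,x_N\in K$ with $x_i$ within $r/(4N)$ of $x+(ir/N)u$. The triangle inequality gives
\[
C_1^{-1}(r/2)^s\leq|\theta x_0-\theta x_N|\leq NC_1(2r/N)^s,
\]
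which is false for large $N$. So $n\leq m$. By symmetry $n=m$, and $\theta$ is bi-Lipschitz on $K$.

Locally, $\theta|_K$ lifts and extends to a Lipschitz map with values in $\R^n$. By Rademacher's theorem, \eqref{eqDiff} holds at almost every point of $K$. At density points the matrix $D(x)$ is uniquely determined, so it is independent of $K$ almost everywhere. It is invertible by the lower Lipschitz bound.

Finally, fix $\gamma,\gamma'\in\GL_n(\Z)$. On the set of $x$ with $\gamma x\sim x$ and $b(\gamma x,x)=\gamma'$, we have $\theta\circ\gamma=\gamma'\circ\theta$. Differentiating at density points gives $D(\gamma x)\gamma=\gamma'D(x)$ almost everywhere on that set. This is \eqref{eqChain}.\epr

\section{ORBIT EQUIVALENCE RIGIDITY}

In this section, $\Gamma\subset\GL_n(\Z)$ is strongly irreducible and proximal. We fix a proximal $h\in\Gamma$, with dominant eigenvalue $\tau$ and eigenvector $v^+$. Then $|\tau|>1$ and $\|h^k\|=O(|\tau|^k)$ for $k\geq0$.

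\subsection{EQUIVARIANT FIELDS OF LATTICES}

We use the following case of the main theorem of \cite{BQ}.

\begin{Thm}\label{ThmBQ}
(Benoist and Quint) Let $G$ be a real Lie group, $G_\Z$ a lattice in $G$, and $\Gamma_0\subset G$ a finitely generated subgroup. Assume that the Zariski closure of $\operatorname{Ad}(\Gamma_0)$ is Zariski connected and semisimple, with no compact factor. Then every $\Gamma_0$-invariant ergodic probability measure on $G/G_\Z$ is carried by a single closed orbit of its stabilizer in $G$.
\end{Thm}

\begin{Lem}\label{Lattices}
Every measurable $\Gamma$-equivariant map $\Ll$ from $\T^n$ to the space of unimodular lattices in $\R^n$ is almost everywhere constant.
\end{Lem}

\bpr Let $H$ be the identity component of the real Zariski closure of $\Gamma$. Replacing $h$ by a power, we may assume that $h\in H$. The group $H$ is irreducible, hence reductive. A matrix commuting with $H$ has $v^+$ as an eigenvector, so it is scalar. Since all determinants are $\pm1$, the centre of $H$ is finite, and $H$ is semisimple.

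Suppose that $U$ is a compact simple factor of $H$. Write $h=h_1u$, with $u\in U$ and $h_1$ centralizing $U$. Then $h_1$ is proximal, so $U$ fixes its dominant eigenvector. The space of $U$-fixed vectors is $H$-invariant, so it is $\R^n$, which is absurd. Thus $H$ has no compact factor.

By Theorem 3 of \cite{Tits}, a Zariski dense subgroup of a connected semisimple group in characteristic zero contains a finitely generated Zariski dense subgroup. So there is a finitely generated $\Gamma_0\subset\Gamma\cap H$, containing $h$, that is Zariski dense in $H$. It is strongly irreducible and proximal, hence ergodic on $\T^n$.

Embed $\Gamma_0$ diagonally in $G=(\R^n\rtimes\SL_n(\R))\times\SL_n(\R)$, and let $G_\Z$ be the lattice of integer points. The first homogeneous factor of $G/G_\Z$ fibres over $\SL_n(\R)/\SL_n(\Z)$, and $\T^n$ is the fibre over the base point. The second factor is the space of unimodular lattices. The image $\sigma$ of $\lambda_n$ under $x\mapsto(x,\Ll(x))$ is thus an invariant ergodic measure on $G/G_\Z$. By Theorem \ref{ThmBQ}, it is carried by one orbit of its stabilizer $\Sigma$.

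The identity component $\Sigma^\circ$ preserves the fibre $\T^n$, so it lies in $\R^n\times\SL_n(\R)$. Each $(v,g)\in\Sigma^\circ$ satisfies
\[
\Ll(x+v)=g\Ll(x)\qquad\text{for almost every }x.
\]
As $\Sigma$ has countably many components, some $\Sigma^\circ$-orbit has positive measure. Therefore the Lie algebra $\mathfrak s$ of $\Sigma^\circ$ projects onto $\R^n$. The stabilizer of a lattice is discrete, so this projection is also injective. Hence $\mathfrak s$ is the graph of a linear map $J:\R^n\to\mathfrak{sl}_n(\R)$. The matrices $J(v)$ commute, because $[\mathfrak s,\mathfrak s]$ projects to zero. Also $J(\gamma v)=\gamma J(v)\gamma^{-1}$ for $\gamma\in\Gamma_0$, because $\Gamma_0\subset\Sigma$.

The matrix $J(v^+)$ is conjugate to $\tau J(v^+)$, so it is nilpotent. The orbit $\Gamma_0v^+$ spans $\R^n$, so $J(\R^n)$ is spanned by commuting nilpotent matrices. Their common kernel is non-zero and $\Gamma_0$-invariant, hence equal to $\R^n$. Thus $J=0$, and $\Ll$ is almost everywhere invariant under each translation.\epr

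\subsection{PROOFS OF THEOREM \ref{OE} AND COROLLARY \ref{CorOut}}

In the next proposition, only one of the two relations has to come from a group.

\begin{Prop}\label{Affine}
Let $\theta$ be an isomorphism from $\Rr_\Gamma|_X$ onto a non-degenerate toral relation. Then there are a non-singular $A\in M_n(\Z)$ with $A\Gamma A^{-1}\subset\GL_n(\Z)$, a point $z\in\Fix(A\Gamma A^{-1})$ and a Borel map $\kappa:X\to\GL_n(\Z)$ such that, almost everywhere,
\[
\theta(x)=\kappa(x)(Ax+z),\qquad D(x)=\kappa(x)A .
\]
\end{Prop}

\bpr Theorem \ref{Lip} applies, by Proposition \ref{Examples}(2). By \eqref{eqChain}, the function $|\det D|$ is invariant, hence constant. By \eqref{eqChain} again, the lattice $\Ll(x)=D(x)^{-1}\Z^n$ satisfies $\Ll(\gamma x)=\gamma\Ll(x)$ whenever $x,\gamma x\in X$. So $\Ll$ extends equivariantly to $\T^n$. After rescaling, Lemma \ref{Lattices} shows that $\Ll(x)=A^{-1}\Z^n$ for a fixed $A\in\GL_n(\R)$. This means that $D(x)=\kappa(x)A$ with $\kappa(x)\in\GL_n(\Z)$, and that $A\Gamma A^{-1}\subset\GL_n(\Z)$.

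Put $\Psi(x)=\kappa(x)^{-1}\theta(x)$. By \eqref{eqChain}, $\Psi(\gamma x)=A\gamma A^{-1}\Psi(x)$ whenever $x,\gamma x\in X$. Extend $\Psi$ to $\T^n$ by this rule. Up to a null set, $\T^n$ is then covered by countably many sets $K$ on which $\Psi$ has derivative $A$ in the sense of \eqref{eqDiff}. For $v\in\R^n$, put
\[
e(x,v)=\Psi(x+v)-\Psi(x)-Av\in\T^n .
\]
For each $K$, the measure of $\{x\in K:x+v\notin K\}$ tends to zero with $v$. Therefore $|e(\cdot,v)|/\|v\|\to0$ in measure as $v\to0$.

We now zoom in, as in Mostow's rigidity argument. For $v\in\R v^+$, equivariance gives
\[
e(h^kx,v)=Ah^kA^{-1}\,e(x,\tau^{-k}v).
\]
Since $\|h^k\|=O(|\tau|^k)$, the right side tends to zero in measure. The left side has the same distribution for all $k$. Hence $e(\cdot,v)=0$ almost everywhere.

The vectors $v$ with $e(\cdot,v)=0$ almost everywhere form a $\Gamma$-invariant additive subgroup of $\R^n$. It contains a line, so it is $\R^n$. Taking $v\in\Z^n$ shows that $A$ is integral. Then $\Psi(x)-Ax$ is invariant under translations, so it equals a constant $z$ almost everywhere. By equivariance, $A\Gamma A^{-1}$ fixes $z$.\epr

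\emph{Proof of Theorem \ref{OE}:} By Proposition \ref{Examples}(2) and Theorem \ref{Lip}, $n=m$. Take $A,z,\kappa$ from Proposition \ref{Affine}. The cocycle $b$ now has values in $\Lambda$, so \eqref{eqChain} gives
\[
\Lambda\kappa(\gamma x)=\Lambda\kappa(x)\,A\gamma^{-1}A^{-1}\qquad(x,\gamma x\in X).
\]
Thus $x\mapsto\Lambda\kappa(x)$ extends to an equivariant map from $\T^n$ to the countable set $\Lambda\backslash\GL_n(\Z)$. A fibre of positive measure is invariant under a finite index subgroup of $\Gamma$, and such a subgroup is ergodic. So the map is constant, say equal to $\Lambda\kappa_0$. Replace $A,z,\kappa$ by $\kappa_0A,\kappa_0z,\kappa\kappa_0^{-1}$. Then $\kappa$ has values in $\Lambda$, and $A\Gamma A^{-1}\subset\Lambda$.

The same argument for $\theta^{-1}$ gives an integral matrix $A'$ such that $A'\Lambda A'^{-1}\subset\Gamma$ and the derivative of $\theta^{-1}$ lies in $\Gamma A'$. That derivative is $D(x)^{-1}\in A^{-1}\Lambda$, so $A^{-1}\in\Gamma A'\Lambda$. Hence $A^{-1}$ is integral and $A^{-1}\Lambda A\subset\Gamma$. This proves that $A\in\GL_n(\Z)$, $A\Gamma A^{-1}=\Lambda$ and $z\in\Fix(\Lambda)$.

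Finally, $\theta$ is injective and agrees piecewise with bijections preserving $\lambda_n$. So $\lambda_n(X)=\lambda_n(Y)$.\epr

\emph{Proof of Corollary \ref{CorOut}:} The Lie algebra of the compact group $\Fix(\Gamma)$ consists of $\Gamma$-fixed vectors, so this group is finite. The affine group $\Fix(\Gamma)\rtimes\mathcal N(\Gamma)$ acts by automorphisms of $\Rr_\Gamma$. By Theorem \ref{OE}, it maps onto $\Out(\Rr_\Gamma)$. An affine map in the full group agrees with some $\gamma\in\Gamma$ on a set of positive measure, hence everywhere. So the kernel is $\Gamma$, which proves the first formula.

Let $A\in\mathcal N(G_n)$. It normalizes the Lie algebra of $\rho_{n-1}(\SL_2(\R))$, and every automorphism of $\mathfrak{sl}_2(\R)$ is induced by $\GL_2(\R)$. By Schur's lemma, $A$ is a scalar multiple of $\rho_{n-1}(g)$ for some $g\in\GL_2(\R)$. This $g$ normalizes $\SL_2(\Z)$, so it is a scalar multiple of an element of $\GL_2(\Z)$. Taking determinants, we obtain
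\[
\mathcal N(G_n)=\pm\rho_{n-1}(\GL_2(\Z)).
\]
The matrix $\rho_{n-1}(g)$ is scalar only when $g$ is scalar, and $\rho_{n-1}(-1)=(-1)^{n-1}$. So $\mathcal N(G_n)/G_n$ is $C_2$ for even $n$ and $C_2\times C_2$ for odd $n$. Finally, the two elementary unipotent matrices have only $0$ as a common fixed point in $\T^2$, so $\Fix(G_2)$ is trivial.\epr

\begin{Rem}
The proof of Proposition \ref{Affine} needs a group action on one side. We have not proved that the map $\theta$ of Theorem \ref{Dicho} is piecewise affine when neither subrelation comes from a subgroup. In that case our conclusions are those of Theorem \ref{Lip}.
\end{Rem}

\section{VON NEUMANN ALGEBRAIC APPLICATIONS}

We use the following results from Section 6 of \cite{Po}. Let $\mathcal A$ be a Cartan subalgebra of a II$_1$ factor $Q$. If the inclusion is rigid and $Q$ has property H relative to $\mathcal A$, then $\mathcal A$ is an \emph{HT Cartan subalgebra}. In that case $\mathcal Aq$ is an HT Cartan subalgebra of $qQq$ for every non-zero projection $q\in\mathcal A$. Any two HT Cartan subalgebras of a II$_1$ factor are unitarily conjugate.

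\medskip
\emph{Proof of Theorem \ref{Factors}:} Let $L^\infty(\T^n)\subset Q\subset N_n$ be a non-amenable subfactor. By \cite{Aoi}, $Q=L(\Rr)$ for a subrelation $\Rr\subset\Ss_n$, which is ergodic and non-amenable. The inclusion $L^\infty(\T^n)\subset Q$ is rigid, by Theorem 1.3 of \cite{JV}.

Since $G_n$ has the Haagerup property, there are positive definite functions $\psi_i\in c_0(G_n)$ with $\psi_i(e)=1$ that converge pointwise to $1$. The completely positive multipliers $fu_g\mapsto\psi_i(g)fu_g$ of $N_n$ preserve $Q$. On $L^2(Q)$ they act as $\sum_g\psi_i(g)e_g$, where $e_g$ is the projection onto $L^2(Q)\cap L^2(\T^n)u_g$. The $e_g$ are orthogonal finite projections in the basic construction of $L^\infty(\T^n)\subset Q$. So $Q$ has property H relative to $L^\infty(\T^n)$, which is therefore an HT Cartan subalgebra of $Q$.

(1) Write also $Q'=L(\Rr')$. By symmetry we may assume that $t\leq1$. Then $Q^t=L(\Rr|_X)$, where $\lambda_n(X)=t$. After composition with an inner automorphism, an isomorphism $Q^t\to Q'$ carries $L^\infty(X)$ onto $L^\infty(\T^m)$. By \cite{FM}, it induces an isomorphism from $\Rr|_X$ onto $\Rr'$. Theorem \ref{Dicho} gives $n=m$.

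(2) A non-amenable subgroup of $\SL_2(\Z)$ contains a hyperbolic matrix, and its finite index subgroups are Zariski dense in $\SL_2(\R)$. So $\Gamma$ and $\Lambda$ are strongly irreducible and proximal. Assuming again that $t\leq1$, we obtain as in (1) an isomorphism from $\Rr_\Gamma|_X$ onto $\Rr_\Lambda$ with $\lambda_n(X)=t$. Theorem \ref{OE} gives $t=1$, $n=m$ and the conjugacy. The converse is immediate.

(3) Up to an inner automorphism, every automorphism of $N_n$ preserves $L^\infty(\T^n)$. By \cite{FM}, the automorphisms preserving this subalgebra form the group $Z^1(\Ss_n,\T)\rtimes\operatorname{Aut}(\Ss_n)$, and the inner ones among them form $B^1(\Ss_n,\T)\rtimes[\Ss_n]$. The quotient is $H^1(\Ss_n,\T)\rtimes\Out(\Ss_n)$.\epr

\end{document}
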